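\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,enumerate}
\usepackage{a4}
\usepackage{parskip}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dv}{div}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{claim}[Theorem]{Claim}

\begin{document}

\title[Homeomorphism types of fake projective planes]{Infinitely many homeomorphism types of fake projective planes in positive characteristic}
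\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In every positive characteristic other than $3$, we construct infinitely many smooth projective surfaces with the \'etale homotopy type of $\PP^2$, no two of which are universally homeomorphic. Thus Yau's solution of Severi's problem and the finiteness of fake projective planes both fail in these characteristics, even up to purely inseparable morphisms. In characteristic $2$, Enriques surfaces also yield smooth fake projective planes which have fundamental group $\Z/2\Z$ and are not uniruled.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

A fake projective plane is a smooth projective surface, different from $\PP^2$, with Betti numbers $b_1=b_3=0$ and $b_2=1$. Two theorems govern these surfaces over $\C$. By Yau \cite{Yau}, they are ball quotients. In particular, a complex surface homotopy equivalent to $\PP^2$ is isomorphic to $\PP^2$, which solves Severi's problem. Secondly, there are only finitely many of them \cite{Mumford}; their classification is the work of Prasad--Yeung \cite{PY} and Cartwright--Steger \cite{CS}.

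The proofs are not available in characteristic $p>0$. This was the motivation for Sch\"utt \cite{S-odd}, \cite{S-2} to admit rational double points and to classify the $\Q_\ell$-cohomology projective planes which come from Enriques surfaces, following the complex case in \cite{HKO}. Smooth surfaces with $q=p_g=0$ and $K^2=9$ were studied in characteristic $p$ by Joshi \cite{Joshi}, who gives characterizations of $\PP^2$ and obtains fake planes by reduction from characteristic zero.

Purely inseparable morphisms do not change the \'etale site. The natural hope is therefore that the two complex theorems survive \emph{up to universal homeomorphism}. We show that they do not. Throughout, `homeomorphic' means universally homeomorphic.

\begin{Theorem}
\label{thm}
Let $k$ be an algebraically closed field of characteristic $p\geq 5$, and let $q>1$ be a power of $p^2$. There is a fake projective plane $Y_q$ over $k$, defined over $\F_p$, with the following properties:
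\begin{enumerate}[(i)]
\item $Y_q$ is simply connected, and it has the \'etale homotopy type of $\PP^2$;
\item $K_{Y_q}$ is ample with $K_{Y_q}^2=(q-7)^2/4$;
\item every smooth projective surface $Y$ homeomorphic to $Y_q$ satisfies $K_Y^2\geq K_{Y_q}^2$.
\end{enumerate}
In particular, the surfaces $Y_q$ are pairwise non-homeomorphic. None of them is homeomorphic to $\PP^2$, or to any smooth surface with a projective lift to characteristic zero.
\end{Theorem}

Since $c_2(Y_q)=3$, the Bogomolov--Miyaoka--Yau inequality fails by an unbounded factor on \emph{all} smooth surfaces in these homeomorphism classes. The last statement of the theorem may be compared with the non-liftable varieties of \cite{AZ}, which share their \'etale site with liftable ones, and with those of \cite{HZ}, where the cohomology ring provides the obstruction. Here the obstruction persists under homeomorphisms, although the homotopy type cannot detect it.

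The surfaces are explicit. With $q=r^2$, $m=(q+1)/2$ and $f=x^2-y^m$, the function field of $Y_q$ is $k(x,y,v)$ where
\begin{equation}
\label{eq:explicit}
v^q=f-\left(\frac{3fx-x^3}{3y^q}\right)^{r}.
\end{equation}

In characteristic $2$ we have a more flexible construction. It also applies to one of Sch\"utt's families of singular planes and turns its members into smooth ones.

\begin{Theorem}
\label{thm2}
Let $k$ be algebraically closed of characteristic $2$.
\begin{enumerate}[(i)]
\item There are infinitely many pairwise non-homeomorphic fake projective planes with the \'etale homotopy type of $\PP^2$.
\item Let $B$ be obtained from a singular Enriques surface by contracting smooth rational curves of root type $3A_3$. Then $B$ has a smooth purely inseparable cover of degree $4$. This is a fake projective plane which has fundamental group $\Z/2\Z$ and is not uniruled.
\end{enumerate}
\end{Theorem}

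The Enriques surfaces in \textit{(ii)} exist and form a one-dimensional family by \cite[Thm.~1.1]{S-2}. We point out two limitations. Our constructions do not cover characteristic $3$ (see Remark \ref{rem:3}). Also, the surfaces $Y_q$ have $p_g>0$, so they are fake projective planes in the topological sense of \cite{S-odd}, but not in the numerical sense of \cite{Joshi}.

The proofs start from weighted hypersurfaces $zw=x^a-y^b$ whose only singularity is a quotient by $\mu_q$, and hence homeomorphic to a smooth point. They belong to the compactifications of $\A^2$ by one curve which were studied over $\C$ in \cite{Mondal}; for weighted hypersurfaces and $\mu_q$-singularities in the context of homology planes, see \cite{Kollar-BMY}. Extracting a $q$-th root removes the singular point, but creates another one. The main point is to modify this cover so that both disappear. For this we use Tango structures \cite{Tango}, \cite{Raynaud} of higher level, as considered in \cite{Wak}, \cite{Zhang}. The idea that a diagonal quotient of a singular surface by an infinitesimal group scheme can be smooth is familiar from the quasi-bielliptic surfaces of \cite{BM}.

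Section \ref{s:set} fixes the terminology and provides two local lemmas. The singular planes are introduced in Section \ref{s:B}, and Section \ref{s:bound} bounds $K^2$ from below on their smooth models. Section \ref{s:tango} exhibits the Tango structure, from which Section \ref{s:smooth} builds a smooth model attaining the bound. This proves Theorem \ref{thm}. Section \ref{s:2} treats characteristic $2$.

\section{Set-up}
\label{s:set}

Let $k$ be algebraically closed of characteristic $p>0$. Surfaces are normal and projective.

\begin{Definition}
A \emph{homeomorphism} $\pi:Y\to B$ of surfaces is a finite surjective morphism of schemes such that $k(Y)/k(B)$ is purely inseparable. If $Y$ is smooth, we call it a \emph{smooth model} of $B$.
\end{Definition}

A power of the absolute Frobenius of $Y$ factors through $\pi$, so being homeomorphic is an equivalence relation. We may always assume that $\pi$ is $k$-linear, since twisting the $k$-structure of $Y$ by an automorphism of $k$ affects neither smoothness nor intersection numbers. Homeomorphic surfaces have equivalent \'etale sites. Every prime divisor on $Y$ is a rational multiple of the pull-back of its image, so $\Q$-factoriality and the Picard number are preserved as well.

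A homeomorphism onto $B$ is the normalization of $B$ in a finite purely inseparable extension of $k(B)$. By excellence, its local structure can be computed after completion. In what follows, $q$ always denotes a power of $p$. The Jacobian criterion gives the first local lemma.

\begin{Lemma}
\label{lem:root}
Let $P\in B$ be a smooth point and $F\in\OO_{B,P}$ with $dF(P)\neq0$. Near $P$, the normalization of $B$ in $k(B)(F^{1/q})$ is given by $v^q=F$. It is smooth, and of degree $q$ over $B$.
\end{Lemma}

\begin{Definition}
Grade $R=k[[X,Y]]=\bigoplus R_i$ by $\Z/q\Z$, giving $X$ and $Y$ invertible degrees. A \emph{$\mu_q$-point} is a point whose complete local ring is isomorphic to such a ring $R_0$.
\end{Definition}

This is a toric singularity, hence rational, and it is smooth for $q=1$. Denote the prime divisors $X=0$ and $Y=0$ by $D_1$ and $D_2$. A Laurent monomial $X^iY^j$ of degree zero has divisor $iD_1+jD_2$. The local class group $\Cl(R_0)$ is cyclic of order $q$ with generator $D_1$, and the canonical class is $-D_1-D_2$.

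\begin{Lemma}
\label{lem:toric}
Let $g\in\Frac(R)$ be a non-zero homogeneous element whose degree has order $d>1$ in $\Z/q\Z$, and let $\varepsilon\in R_0^\times$. The normalization of $R_0$ in the field obtained by adjoining $(g^d\varepsilon)^{1/d}$ is a $\mu_{q/d}$-point. Pull-back of local divisor classes to it is surjective.
\end{Lemma}

\begin{proof}
Multiplying the grading by a unit, we may assume that $\deg g=q/d$. Put $\deg T=-1$, and let
\[
R'=\bigoplus_{i=0}^{q-1}R_iT^i\subset R[T]/(T^q-\varepsilon)
\]
be the part of degree zero. This is a finite local $R_0$-algebra of dimension two, whose maximal ideal is the degree zero part of $(X,Y)$. As $T$ is a unit, that ideal is generated by $X'=XT^{\deg X}$ and $Y'=YT^{\deg Y}$. Hence $R'=k[[X',Y']]$.

Grade $R'$ by $R_i'=R_iT^i$, and let $R''$ be the sum of the $R'_i$ with $i$ divisible by $q/d$. By definition, $R''$ is a $\mu_{q/d}$-point; in particular it is normal. Its fraction field is generated over $\Frac(R_0)$ by $gT^{q/d}$, whose $d$-th power is $g^d\varepsilon$. Finally, the divisor $X=0$ pulls back to the divisor $X'=0$.
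\end{proof}

\section{Singular homotopy planes}
\label{s:B}

Let $a,b\geq2$ be coprime integers such that
\[
ab=q+1.
\]
Both are prime to $p$. Consider the normal surface
\[
B=B_{a,b}:\quad zw=x^a-y^b\quad\text{in }\PP(b,a,1,q),
\]
with coordinates $(x:y:z:w)$. Let $C$ be the irreducible curve $z=0$, and let $o=(0:0:0:1)\in C$.

\subsection{Charts}
\label{ss:charts}

The complement of $C$ is $\A^2$, with coordinates $x,y$ obtained by setting $z=1$. We write
\[
f=x^a-y^b\in k[x,y]
\]
for the function $w/z^q$. The class group of $B$ is generated by $C$, and adjunction gives $K_B\sim-(a+b)C$.

The chart $w\neq0$ is the spectrum of the degree zero part of $k[X,Y]$, where $X,Y$ have degrees $b,a\in\Z/q\Z$. With $Z=X^a-Y^b$, which has degree $1$, the affine coordinates become
\begin{equation}
\label{eq:trans}
x=X/Z^b,\qquad y=Y/Z^a,\qquad f=Z^{-q}.
\end{equation}
Thus $o$ is a $\mu_q$-point, and $C$ generates its local class group.

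The remaining points of $C$ lie in the chart where the homogeneous coordinates $x,y$ are both non-zero. Choose $\lambda=x^iy^j$ with $bi+aj=1$, and put
\[
s=x^a/y^b,\qquad \zeta=z/\lambda,\qquad u=w/\lambda^q.
\]
The chart is given by $\zeta u=s^{-bi}(s-1)$. Hence $B$ is smooth along $C\setminus\{o\}\cong\A^1$, the functions $\zeta,u$ are \'etale coordinates there, and
\begin{equation}
\label{eq:trans2}
f=u/\zeta^q.
\end{equation}

\subsection{A partial resolution}
\label{ss:tilde}

Let $\tilde B$ be the blow-up of $\PP(b,a,1)$ at the smooth point $(1:1:0)$. Denote the exceptional curve by $\tilde C$ and the strict transform of $z=0$ by $E$. The center is the transversal intersection of $z=0$ and $x^a=y^b$. By the charts above,
\[
(x:y:z)\mapsto\bigl(x:y:z:(x^a-y^b)/z\bigr)
\]
therefore extends to a birational morphism $\tilde B\to B$. It contracts $E$ to $o$ and maps $\tilde C$ onto $C$. From $E^2=\frac1{ab}-1$ and $\tilde C.E=1$ we obtain
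\begin{equation}
\label{eq:C2}
\tilde C^2=-1,\qquad C^2=-1+\frac{ab}{ab-1}=\frac1q.
\end{equation}
There are three special points on $E$. At $P_1=(0:1:0)$ and $P_2=(1:0:0)$, the local class of $E$ has order $a$ and $b$, respectively. The third is $P_3=E\cap\tilde C$.

\subsection{Homotopy type}

\begin{Lemma}
\label{lem:homotopy}
Every smooth model $Y$ of $B_{a,b}$ is simply connected and has the Betti numbers of $\PP^2$. There is a finite morphism $Y\to\PP^2$ which induces isomorphisms on all \'etale homotopy groups.
\end{Lemma}

\begin{proof}
The surface $B$ is rational with rational singularities. Hence it is simply connected, and $H^i(B,\OO_B)=0$ for $i>0$. The Artin--Schreier sequence gives $H^i(B,\Z/p\Z)=0$ for $i>0$. For a prime $\ell\neq p$, the decomposition $B=\A^2\sqcup\A^1\sqcup\{o\}$ shows that $B$ has the same cohomology groups as $\PP^2$ with coefficients in $\Z/\ell\Z$ or $\Q_\ell$. These topological statements carry over to $Y$.

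For large $N$, the divisor $p^NC$ is very ample. By \eqref{eq:C2}, a general projection yields a finite morphism $Y\to B\to\PP^2$ whose degree is a power of $p$. Pull-back on cohomology with $\Z/\ell\Z$-coefficients is then injective, and thus bijective. A morphism of simply connected smooth varieties which induces isomorphisms on cohomology with all finite coefficients does so on \'etale homotopy groups, by \cite[Thms.~4.3, 11.1]{AM}.
\end{proof}

\section{A lower bound for smooth models}
\label{s:bound}

The curve $C$ has a cusp of type $(a,b)$ at $o$. As $a$ and $b$ are prime to $p$, no homeomorphism can remove this cusp, and the genus formula forces the canonical class of a smooth model to be large.

\begin{Proposition}
\label{prop:bound}
Assume that $q>a+b+1$. If $Y$ is a smooth model of $B_{a,b}$, then $K_Y$ is ample and
\[
K_Y^2\geq(q-a-b-1)^2.
\]
\end{Proposition}

We use adjunction with Shokurov's different, which holds for surfaces in any characteristic \cite[3.35, Thm.~3.36, \S4.1]{Kollar-MMP}.

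\begin{Lemma}
\label{lem:diff}
Let $F$ be an irreducible curve of geometric genus $g$ on a $\Q$-factorial surface $X$. Then
\[
(K_X+F).F=2g-2+\sum_{P\in F}d_P(F),
\]
where $d_P(F)\geq0$ is the degree of the different over $P$. If $d_P(F)<1$, then $d_P(F)=1-\frac1n$ for a positive integer $n$ which annihilates the local class group at $P$.
\end{Lemma}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
Let $D\subset Y$ be the reduced preimage of $C$, and let $\tilde Y$ be the normalization of $\tilde B$ in $k(Y)$. Denote by $\tilde D,F,Q_i$ the reduced preimages of $\tilde C,E,P_i$ in $\tilde Y$. The birational morphism $\gamma:\tilde Y\to Y$ has $F$ as its only exceptional curve. Write
\[
\gamma^*D=\tilde D+\mu F,\qquad\tau=\tilde D.F,
\]
with positive rational numbers $\mu,\tau$. The pull-backs of $C$ and $\tilde C$ have the same multiplicity, so \eqref{eq:C2} gives $\tilde D^2/D^2=\tilde C^2/C^2=-q$. Since $D^2=\tilde D^2+\mu\tau$, we find
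\begin{equation}
\label{eq:mutau}
\mu\tau=(q+1)D^2=ab\,D^2.
\end{equation}

Suppose that $nF$ is Cartier at $Q_1$. A suitable $p^N$-th power of a local equation lies in $k(\tilde B)$. Near $P_1$, its divisor is $np^jE$ for some $j\in\Z$, and hence $a\mid n$. The same argument applies at $Q_2$. By Lemma \ref{lem:diff},
\[
d_{Q_1}(F)\geq1-\tfrac1a,\qquad d_{Q_2}(F)\geq1-\tfrac1b.
\]
The curves $\tilde D$ and $F$ meet only at $Q_3$. If $n$ annihilates the local class group there, then $n\tau$ is a positive integer. Thus Lemma \ref{lem:diff} also yields
\[
d_{Q_3}(F)+\tau\geq\max(1,\tau),\qquad d_{Q_3}(\tilde D)+\tau\geq1.
\]
For $\Delta=K_{\tilde Y}+\tilde D+F$, it follows that
\[
\Delta.F\geq\max(1,\tau)-\tfrac1a-\tfrac1b\geq\bigl(1-\tfrac1a-\tfrac1b\bigr)\tau,\qquad\Delta.\tilde D\geq-1.
\]
Together with \eqref{eq:mutau}, this gives
\[
(K_Y+D).D=\Delta.\gamma^*D\geq-1+(ab-a-b)D^2.
\]
Because $Y$ is smooth, $D^2$ is a positive integer. Therefore
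\[
K_Y.D\geq(q-a-b)D^2-1\geq(q-a-b-1)D^2>0.
\]
As $Y$ has Picard number one, $K_Y$ is ample and $K_Y^2=(K_Y.D)^2/D^2\geq(q-a-b-1)^2$.
\end{proof}

\section{A Tango structure}
\label{s:tango}

In this section and the next, we assume that $p\geq5$ and that $q=r^2$ for a power $r>1$ of $p$. Then $m=(q+1)/2$ is odd and at least $13$. We take
\[
B=B_{2,m},\qquad f=x^2-y^m,\qquad L=k(B)=k(x,y).
\]
Give $x,y$ the weights $m,2$. We denote by $L^r$ the subfield of $r$-th powers and put $L_f=L^r(f)$. The construction rests on the two functions
\begin{equation}
\label{eq:xi}
\xi=\frac{fx-x^3/3}{y^q},\qquad\eta=\xi-\frac23\,\frac{x^q}{y^qf^{m-2}}.
\end{equation}
Both are homogeneous of weight $2-m$, and $\xi-\eta\in L_f$.

\begin{Lemma}
\label{lem:xi}
\begin{enumerate}
\item $d\xi\wedge df=d\eta\wedge df=m\,dx\wedge dy$.
\item $\eta=G/f^{m-2}$ for a polynomial $G\in k[x,y]$ of weight $q(m-2)$.
\end{enumerate}
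\end{Lemma}

\begin{proof}
Since $q=2m-1$, we have
\[
d\xi\wedge df=\frac{f-x^2}{y^q}\,dx\wedge df=\frac{(-y^m)(-my^{m-1})}{y^q}\,dx\wedge dy=m\,dx\wedge dy.
\]
The same holds for $\eta$ because $\xi-\eta\in L_f$. For (2), put $G=f^{m-2}\eta$. Then
\[
y^qG=(x^2-y^m)^{m-2}\bigl(\tfrac23x^3-xy^m\bigr)-\tfrac23x^{2m-1}.
\]
Modulo $y^{2m}$, the right-hand side equals
\[
-\bigl(1+\tfrac23(m-2)\bigr)x^{2m-3}y^m=-\tfrac q3\,x^{2m-3}y^m=0.
\]
As $2m>q$, we see that $G$ is a polynomial. Its weight is $(2m-1)(m-2)$.
\end{proof}

Thus $\xi$ and $\eta$ are \'etale coordinates along the fibres of $f$, on $y\neq0$ and on $f\neq0$ respectively. These two open sets cover $\A^2\setminus\{0\}$. On each general fibre the two coordinates differ by an $r$-th power; this is the Tango structure. Translation in either coordinate defines the same action of $\alpha_r$, which we now express through Hasse derivatives.

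By Lemma \ref{lem:xi} (1), the pair $\xi,f$ is a $p$-basis of $L$. Hence $1,\xi,\dots,\xi^{r-1}$ is a basis of $L$ over $L_f$. Define $L_f$-linear operators on $L$ by
\[
\partial_i(\xi^n)=\binom ni\xi^{n-i}\qquad(0\leq i,n<r).
\]

\begin{Lemma}
\label{lem:D}
The operator $\partial_i$ preserves $k[x,y]$ and raises weights by $i(m-2)$.
\end{Lemma}

\begin{proof}
On $U=\{y\neq0\}$, the map $(\xi,f):U\to\A^2$ is \'etale. Hence $\OO(U)$ is generated over $\OO(U)^r$ by the monomials $\xi^nf^j$ with $0\leq n,j<r$, and $\partial_i$ preserves $\OO(U)$. Hasse derivatives commute with translation, so $\partial_i(\eta^n)=\binom ni\eta^{n-i}$ for $n<r$. The same argument thus applies on $\{f\neq0\}$. A function which is regular on both open sets is a polynomial.

The $k^\times$-action given by the weights preserves $L_f$, and $\xi$ has weight $2-m$. This implies the second statement.
\end{proof}

\section{Smooth models}
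\label{s:smooth}

Put $t=f^{1/r}$ and
\[
L'=L\bigl(t,(t-\xi)^{1/r}\bigr)=L\bigl((f-\xi^r)^{1/q}\bigr).
\]
This is the field from \eqref{eq:explicit}; it has degree $q$ over $L$. Since $\xi-\eta\in L_f=L(t)^r$, we also have
\begin{equation}
\label{eq:eta}
L'=L\bigl((f-\eta^r)^{1/q}\bigr).
\end{equation}
Let $\pi:Y_q\to B$ be the normalization of $B$ in $L'$.

\begin{Proposition}
\label{prop:smooth}
The surface $Y_q$ is smooth, and $K_{Y_q}^2=(m-4)^2$.
\end{Proposition}

\begin{Remark}
Without the term $\xi^r$, we would obtain the hypersurface $zv^q=x^2-y^m$ in $\PP(m,2,1,1)$. It is smooth except over the origin of $\A^2$. The extra term makes the cover smooth over the origin and does no harm elsewhere.
\end{Remark}

\subsection{Away from the origin and from $o$}
\label{ss:generic}

At a point of $\A^2\setminus\{0\}$, one of $\xi,\eta$ is regular, and $df\neq0$. Lemma \ref{lem:root} applies to $F=f-\xi^r$ or to $F=f-\eta^r$.

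In the homogeneous coordinates of $B$, we have $\xi=z^{m-2}(\frac23x^3-xy^m)/y^q$. This is regular along $C\setminus\{o\}$. There, by \eqref{eq:trans2}, Lemma \ref{lem:root} applies to
\[
F=\zeta^q(f-\xi^r)=u-\zeta^q\xi^r,\qquad dF=du.
\]

\subsection{The point $o$}

By Lemma \ref{lem:xi} (2) and \eqref{eq:trans}, the function $\eta=G(X,Y)$ is regular at $o$, and
\[
f-\eta^r=Z^{-q}\,(1-Z^q\eta^r).
\]
The second factor is a unit, and the degree of $Z^{-1}$ has order $q$. By \eqref{eq:eta} and Lemma \ref{lem:toric} with $d=q$, the surface $Y_q$ is smooth over $o$.

\subsection{The origin}

Let $R=k[x,y]$ and $A=R[t]=\bigoplus_{i<r}Rt^i$. The ring $A$ is normal, since the hypersurface $t^r=f$ has a single singular point. We have
\[
(L')^r=L_f(\xi-t)\subset L(t)=\Frac(A).
\]
Therefore $A'=A\cap(L')^r$ is the integral closure of $R^r$ in $(L')^r$. Raising to the $r$-th power identifies the coordinate ring of $\pi^{-1}(\A^2)$ with $A'$. So it suffices to prove that $A'$ is regular at the point over the origin. Geometrically, we are looking at the quotient of $t^r=f$ by the action of $\alpha_r$ which translates $\xi$ and $t$ simultaneously.

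\begin{claim}
The map $\sigma(g)=\sum_{i<r}\partial_i(g)(-t)^i$ is a $k$-linear bijection $R\to A'$.
\end{claim}

\begin{proof}
The formula defines an $L_f$-linear map $\sigma:L\to L(t)$ with $\sigma(\xi^n)=(\xi-t)^n$ for $n<r$. Since $(\xi-t)^r\in L_f$, its image is $(L')^r$. It is injective, because $g$ is the coefficient of $t^0$ in $\sigma(g)$. Finally, $\sigma(g)$ lies in $A$ if and only if all $\partial_i(g)$ lie in $R$. By Lemma \ref{lem:D}, this is equivalent to $g\in R$.
\end{proof}

Transport the multiplication of $A'$ to $R$ by $\sigma(g*h)=\sigma(g)\sigma(h)$. Reading off the coefficient of $t^0$, and using $(-t)^r=-f$, we obtain
\begin{equation}
\label{eq:star}
g*h=gh-f\sum_{0<i<r}\partial_i(g)\,\partial_{r-i}(h).
\end{equation}
The maximal ideal of $(R,*)$ over the origin is the subspace $\mm=(x,y)\subset R$. Let $\mm*\mm$ denote its square in $(R,*)$, and $\mm^2$ its square for the usual product.

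\begin{claim}
$\mm^2\subset\mm*\mm$.
\end{claim}

\begin{proof}
For $g=x^r$ or $y^r$, formula \eqref{eq:star} gives $g*h=gh$. Hence $\mm*\mm$ contains all monomials of sufficiently large weight. Now let $g,h\in\mm$ be monomials. By \eqref{eq:star} and Lemma \ref{lem:D}, the difference $gh-g*h$ is homogeneous of larger weight than $gh$, and it lies in $fR\subset\mm^2$. The claim follows by descending induction on the weight.
\end{proof}

Thus $\mm/(\mm*\mm)$ is spanned by $x$ and $y$. Since $A'$ has dimension two, it is regular at this point. We conclude that $Y_q$ is smooth.

\subsection{The canonical class}

We work over $B\setminus\{0,o\}$. By \ref{ss:generic}, the cover is given locally by equations $v_i^q=F_i$, where $dF_i=h_i^q\,df$ is nowhere zero and $h_i$ is a local equation of $C$. Hence there is an exact sequence of vector bundles
\[
0\to\mathcal N\to\pi^*\Omega_B^1\to\Omega^1_{Y_q}\to\Omega^1_{Y_q/B}\to0.
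\]
Here $\mathcal N\cong\pi^*\OO(-qC)$ is generated by the $dF_i$, and the line bundle $\Omega^1_{Y_q/B}$ is generated by the $dv_i$.

On an overlap, write $v_j=\sum_nc_nv_i^n$ with $c_n\in\OO_B$, and put $c=\sum_nnc_nv_i^{n-1}$. Then $dv_j=c\,dv_i$ in $\Omega^1_{Y_q/B}$. On the other hand, $F_j=\sum_nc_n^qF_i^n$ gives $dF_j=c^q\,dF_i$. Therefore $(\Omega^1_{Y_q/B})^{\otimes q}\cong\mathcal N$. Taking determinants, we obtain the numerical equivalence
\[
K_{Y_q}\equiv\pi^*\bigl(K_B+(q-1)C\bigr)=(m-4)\,\pi^*C.
\]
As $(\pi^*C)^2=q\,C^2=1$, this finishes the proof of Proposition \ref{prop:smooth}. \qed

\subsection{Proof of Theorem \ref{thm}}

The construction is defined over $\F_p$. Part \textit{(i)} is Lemma \ref{lem:homotopy}. For $(a,b)=(2,m)$ we have
\[
q-a-b-1=m-4=(q-7)/2\geq9,
\]
so \textit{(ii)} and \textit{(iii)} follow from Propositions \ref{prop:bound} and \ref{prop:smooth}.

By \textit{(iii)}, the homeomorphism class of $Y_q$ determines $q$, and all its smooth members have $K^2\geq81$. In characteristic zero, a smooth projective surface with $b_1=0$ and $b_2=1$ has $\chi(\OO)=1$ by Hodge theory, and hence $K^2=9$ by Noether's formula. Betti numbers and $K^2$ are constant in smooth projective families, so no smooth member of the class lifts. \qed

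\begin{Example}
Noether's formula gives $\chi(\OO_{Y_q})=(K_{Y_q}^2+3)/12$. The first cases are:
\[
\begin{array}{|ccccc|}
\hline
p&q&f&K^2&\chi(\OO)\\
\hline\hline
5&25&x^2-y^{13}&81&7\\
7&49&x^2-y^{25}&441&37\\
11&121&x^2-y^{61}&3249&271\\
5&625&x^2-y^{313}&95481&7957\\
\hline
\end{array}
\]
\end{Example}

\begin{Remark}
\label{rem:3}
The denominator $3$ in \eqref{eq:xi} reflects a real obstruction. For $p=3$, the integer $(m-4)^2+3$ is not divisible by $12$, so no smooth model of $B_{2,m}$ attains the bound of Proposition \ref{prop:bound}. We do not know whether infinitely many of the $B_{a,b}$ have smooth models in characteristic $3$.
\end{Remark}

\section{Characteristic two}
\label{s:2}

Let $p=2$. Here every exact differential on a curve has even divisor, so Tango structures come for free. This allows us to work with a general function $f$, and to lower the order of the singularities in steps of four.

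\begin{Proposition}
\label{prop:2}
Let $B$ be a surface such that every singular point $P$ is a $\mu_{q_P}$-point with $4\mid q_P$. Assume that there is a Weil divisor $M$ such that
\begin{enumerate}
\item $K_B+M\in2\Cl(B)$;
\item the local class of $M$ has order two at each singular point.
\end{enumerate}
Then there is a homeomorphism $Y\to B$ of degree $4$ such that $Y$ is smooth over the smooth locus of $B$ and has a $\mu_{q_P/4}$-point over each singular point $P$. Pull-back on the local class groups is surjective.
\end{Proposition}

\subsection{Proof of Proposition \ref{prop:2}}

The divisor $2M$ is Cartier. After adding a large even multiple of an ample Cartier divisor to $M$, we may assume that $\OO(2M)$ is globally generated and generates $2$-jets at all smooth points. On the smooth locus it is a square, so critical points of its sections are well defined. A general section does not vanish at the singular points. Moreover, its critical points are non-degenerate and do not lie on its zero divisor: at a given smooth point, each of these two failures imposes three independent conditions. We regard such a section as a function $f\in L=k(B)$ with $\dv(f)+2M\geq0$.

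By (1), there are a rational $2$-form $\omega$ and a divisor $N$ with $\dv(\omega)=2N-M$. For $g\in L$, let $u_g=(df\wedge dg)/\omega$. Choose $g$ with $u_g\neq0$ and put
\[
L'=L\bigl((u_g^2f)^{1/4}\bigr)=L\bigl(f^{1/2},(u_gf^{1/2})^{1/2}\bigr).
\]
This field has degree $4$ over $L$, and it is independent of $g$. Indeed, $f,g$ is a $2$-basis, so any other choice has the form $g'=\alpha+\beta g$ with $\alpha,\beta\in L^2(f)$. Then $u_{g'}=\beta u_g$, and $\beta$ is a square in $L(f^{1/2})$. For the same reason, after completing at a point we may choose $g$ in the fraction field of the complete local ring. Let $Y$ be the normalization of $B$ in $L'$.

\emph{Smooth points.} Let $h,n$ be local equations of $M,N$ at a smooth point $P$. Replacing $f$ by $h^2f$ and $\omega$ by $hn^{-2}\omega$ multiplies $u_g^2f$ by $(hn)^4$. So we may assume that $f$ is regular and that $\omega$ is a generator at $P$. If $df(P)\neq0$, we choose $g$ such that $u_g$ is a unit, and Lemma \ref{lem:root} applies to $u_g^2f$.

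Otherwise $P$ is a non-degenerate critical point and $f(P)\neq0$. For local coordinates $g_1,g_2$, the functions $u_{g_1},u_{g_2}$ then generate $\mm_P$. The local ring $\OO'$ of $Y$ over $P$ contains the unit $f^{1/2}$ and the elements $s_i=(u_{g_i}f^{1/2})^{1/2}$. Thus $\mm_P\OO'=(s_1^2,s_2^2)$. Being normal of dimension two, $\OO'$ is Cohen--Macaulay, and hence free of rank $4$ over $\OO_{B,P}$. Therefore
\[
4=\dim_k\OO'/(s_1^2,s_2^2)=4\dim_k\OO'/(s_1,s_2),
\]
and $\OO'$ is regular.

\emph{Singular points.} We work in the complete local ring $R_0$ at $P$, with $q=q_P$, $\deg X=1$ and $\deg Y=c$ for an odd integer $c$. The monomials $U=X^q$ and $g=Y/X^c$ form a basis of the Laurent monomials of degree zero. Hence
\[
\theta=\frac{dU}{U}\wedge\frac{dg}{g}
\]
has divisor $-D_1-D_2$. Locally $\dv(f)=-2M$, and $M\sim-\frac q2D_1$ by (2). So $f=U\varepsilon h^2$ with $\varepsilon\in R_0^\times$ and $h\in\Frac(R_0)$.

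The derivation $U\partial/\partial U$ multiplies each monomial by an integer, so it maps $R_0$ into the maximal ideal. It follows that $df\wedge dg$ is a unit multiple of $fg\,\theta$. Consequently,
\[
\dv(u_g)=-M-2N-(c+1)D_1.
\]
With $\Gamma=M+N+\frac{c+1}2D_1$, this gives
\[
\dv(u_g^2f)=-4\Gamma,\qquad2\Gamma=M-\dv(u_g)\sim M.
\]
Thus the local class of $\Gamma$ has order $4$. In other words,
\[
u_g^2f=(X^{jq/4}h')^4\varepsilon'
\]
with $j$ odd, $h'\in\Frac(R_0)$ and $\varepsilon'\in R_0^\times$. Lemma \ref{lem:toric} with $d=4$ completes the proof. \qed

\subsection{Simply connected planes}
\label{ss:2i}

Let $q=4^j$, where $j>1$ is prime to $10$. Then $5$ divides $q+1$ exactly once. Put $b=(q+1)/5$ and start from $B=B_{5,b}$.

This surface has a single singular point, which is a $\mu_q$-point, and the global divisor $C$ generates its local class group. The local class of $K_B$ is even, since it equals $-(c+1)D_1$ in the notation above. As $q/2$ is even too, $M=K_B+2nC$ satisfies the assumptions of Proposition \ref{prop:2} for a suitable $n$. The resulting cover is smooth outside a single $\mu_{q/4}$-point, whose local class group is generated by the pull-back of $C$. After $j$ steps we arrive at a smooth model of $B_{5,b}$.

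By Lemma \ref{lem:homotopy}, this model has the \'etale homotopy type of $\PP^2$. By Proposition \ref{prop:bound}, all smooth surfaces homeomorphic to it have ample canonical class with $K^2\geq(q-b-6)^2$. The bound tends to infinity with $j$, so infinitely many homeomorphism classes occur. This proves Theorem \ref{thm2} \textit{(i)}.

\subsection{Planes from Enriques surfaces}
\label{ss:2ii}

Let $S$ be a singular Enriques surface, i.e.\ one whose Picard scheme has $\operatorname{Pic}^\tau=\mu_2$. Then $K_S\sim0$, the universal cover is a K3 surface $X$ of degree two over $S$, and $\Num(S)$ is even and unimodular of rank $10$ (see \cite{BM}, \cite[\S\S2, 5]{S-2}). Let $S\to B$ contract smooth rational curves of root type $R=3A_3$. Each singular point has the equation $xy=z^4$ by \cite{Artin-RDP}, so it is a $\mu_4$-point.

\begin{Lemma}
\label{lem:G}
There is a Weil divisor $W$ on $B$ which generates each of the three local class groups.
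\end{Lemma}

\begin{proof}
Intersecting with the exceptional curves identifies the sum of the local class groups with $R^\vee/R$ \cite{Lipman}. This group is $(\Z/4\Z)^3$, with discriminant form $-\frac34\sum n_i^2\bmod2\Z$. Let $R'$ be the primitive closure of $R$ in $\Num(S)$ and $J=R'/R$. By unimodularity, the image of $\Num(S)$ in $R^\vee/R$ is $J^\perp$.

As $\Num(S)$ is even, $J$ is isotropic. For $(n_1,n_2,n_3)\in J$, this forces all $n_i$ to be even, and an even number of them to be non-zero. Thus $\sum n_i\equiv0\bmod4$. Hence $(1,1,1)\in J^\perp$.
\end{proof}

Since $K_B\sim0$, Proposition \ref{prop:2} applies with $M=2W$. It produces a smooth model $Y$ of degree $4$ over $B$. Contracting the nine curves leaves $b_1=b_3=0$ and $b_2=1$. The fibres of $S\to B$ are simply connected, so
\[
\pi_1(Y)=\pi_1(B)=\pi_1(S)=\Z/2\Z.
\]

Suppose that $Y$ is uniruled. Then so are $S$ and its \'etale cover $X$. The difference $b_2-\rho$ vanishes for ruled surfaces and cannot increase on passing to the target of a dominant rational map \cite{Shioda}. Hence $\rho(X)=22$. However, the K3 cover of a singular Enriques surface is ordinary \cite[\S2]{Crew}, and an ordinary K3 surface has $\rho\leq20$ \cite{Artin-K3}. This is a contradiction.

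\subsection{Conclusion}

This establishes part \textit{(ii)} of Theorem \ref{thm2}. Part \textit{(i)} was shown in \ref{ss:2i}, so the theorem follows. \qed

\end{document}
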